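\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\G}{\mathbf G}
\newcommand{\bS}{\mathbf S}
\newcommand{\W}{\mathbf W}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\Piv}{Piv}

\title[Sharp thresholds at almost every exponent]{Sharp thresholds for all subgraphs of small degree\\ at almost every exponent}
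\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\alpha\in(0,1)$ be irrational and not a Liouville number. We determine the threshold for the appearance in $G(n,p)$, up to a factor $1+o(1)$, of every graph of bounded degree whose threshold has order $n^{-\alpha}$. The graph may be spanning, nothing is assumed about its structure, and degrees up to $n^{1/(\ln\ln n)^{C}}$ are allowed. The threshold is given by an explicit first moment formula in which small subgraphs are sampled without replacement. For these graphs the logarithm in the fractional Kahn--Kalai bound can therefore be replaced by $5/4+o(1)$, and by $1+o(1)$ when the girth tends to infinity. In general it cannot be replaced by $1+o(1)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $H=H(n)$ be a graph on $[n]:=\{1,\ldots,n\}$ with at least one edge; smaller graphs are padded with isolated vertices. The \emph{threshold} $p_c(H)$ is the value of $p$ at which $\G\sim G(n,p)$ contains a copy of $H$ with probability $1/2$. It is \emph{sharp} if, for every fixed $\eps>0$, this probability tends to $0$ at $(1-\eps)p_c(H)$ and to $1$ at $(1+\eps)p_c(H)$.

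For fixed $H$, the order of $p_c(H)$ was found by Erd\H os and R\'enyi~\cite{ER} and Bollob\'as~\cite{Bol}. When $H$ grows with $n$, general theorems locate $p_c(H)$ up to a logarithmic factor, while its asymptotic value is known for particular families. These include factors of strictly $1$-balanced graphs~\cite{BHKMP,Heckel,Rio22}, powers of Hamilton cycles~\cite{MPPS,Zh}, and a wide class of regular graphs with good expansion, treated by Zhukovskii~\cite{Zh}; see also Riordan's second moment theorem~\cite{Rio00}. All these results rely on the structure of $H$. Perkins~\cite{Perkins} and Zhukovskii~\cite{Zh} ask for general results on the exact asymptotics, and in particular when a first moment computation gives the right constant.

In this paper we replace structural assumptions on $H$ by an arithmetic assumption on the density. For almost every $\alpha\in(0,1)$, and for \emph{every} graph $H$ of bounded degree with threshold of order $n^{-\alpha}$, we show that
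\begin{itemize}
\item $p_c(H)$ is asymptotic to an explicit quantity $p^*(H)$, defined by subgraph counts of $H$;
\item $p_c(H)$ is at most $5/4+o(1)$ times the usual first moment bound;
\item $p_c(H)$ is asymptotic to that bound if the girth of $H$ tends to infinity.
\end{itemize}

\subsection{Expectation threshold}
Write $v(J)$ and $e(J)$ for the numbers of vertices and edges of a graph $J$, and $N(J,H)$ for the number of subgraphs of $H$ isomorphic to $J$. Let
$$
\rho(J):=\frac{N(J,H)}{N(J,K_n)},\qquad q(H):=\max_{J\subset H,\ e(J)\ge1}\rho(J)^{1/e(J)}.
$$
Thus $q(H)$ is the least $p$ at which every $J$ is expected to have at least as many copies in $\G$ as it has in $H$. It is the fractional expectation threshold of $H$, with the conventional constant $1/2$ replaced by $1$; see~\cite{DKP,MNSZ}. The \emph{expectation threshold} $p_e(H)$ of Kahn and Kalai~\cite{KK} is the largest $p$ for which some family $\mathcal G$ of graphs on $[n]$ satisfies $\sum_{J\in\mathcal G}p^{e(J)}\le1/2$ and has a member inside every copy of $H$. Such a family has $\sum_{J\in\mathcal G}\rho(J)\ge1$. This, Markov's inequality and the theorem of Park and Pham~\cite{PP}, whose fractional version is due to Frankston, Kahn, Narayanan and Park~\cite{FKNP}, give
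\begin{equation}\label{eq:KK}
p_e(H)\le q(H)\le 2p_c(H)=O(p_e(H)\ln n).
\end{equation}
Recent preprints show that $q(H)=O(p_e(H))$~\cite{OAI1}, and that the last bound holds with the naive subgraph expectation threshold in place of $p_e(H)$~\cite{OAI2}. They leave the logarithmic gap in place.

Irrational exponents are known to be special. Shelah and Spencer~\cite{SS} proved the first order zero-one law for $G(n,n^{-\alpha})$ with $\alpha$ irrational. Friedgut~\cite{Friedgut} proved that coarse thresholds of graph properties occur only at rational powers of $n$. So at an irrational exponent $p_c(H)$ is sharp, but Friedgut's theorem does not say where it is.

\subsection{Sharp thresholds}
Let $\mu_J=\mu_J(p):=n^{v(J)}p^{e(J)}/\aut(J)$. We call a connected graph $P$ a \emph{$p$-atom} if
$$
n^{v(P)}p^{e(P)}<n^{v(P')}p^{e(P')}\qquad\text{for every proper subgraph $P'\subset P$ with $v(P')\ge1$.}
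$$
An atom with an edge has fewer than $n$ expected copies in $\G$, and a large graph may need a positive proportion of them. To account for this, put
$$
\pi(k,\mu):=\prod_{i=0}^{k-1}\max\Big\{0,1-\frac i\mu\Big\},\qquad
\Pi_p(J):=\prod_{P}\pi\big(N(P,J),\mu_P\big),
$$
where $P$ ranges over the isomorphism types of $p$-atoms with at least one edge. For an integer $\mu$, the number $\pi(k,\mu)$ is the probability that $k$ independent uniform samples from $\mu$ objects are distinct. We say that $H$ is \emph{$p$-feasible} if
\begin{equation}\label{eq:feasible}
\rho(J)\le p^{e(J)}\,\Pi_p(J)\qquad\text{for every }J\subset H.
\end{equation}
As $p$ increases, each $\mu_P$ increases and the set of atoms shrinks. Hence feasibility is monotone in $p$, and we define
$$
p^*(H):=\inf\{p:\ H\text{ is $p$-feasible}\}.
$$

Call $\alpha\in(0,1)$ \emph{Diophantine} if it is irrational and not a Liouville number. Equivalently, there is an integer $\kappa\ge1$ with $\|k\alpha\|\ge(2k)^{-\kappa}$ for all $k\ge1$, where $\|\cdot\|$ is the distance to the nearest integer. Almost all numbers, and all algebraic irrationals, have this property. Here is our main result; whp means with probability tending to $1$.

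\begin{theorem}\label{th:main}
For every Diophantine $\alpha$ there is $C$ such that the following holds with $\gamma:=(\ln\ln n)^{-C}$. Let $p=n^{-\alpha+O(\gamma)}$, let $H$ be any graph on $[n]$ with maximum degree at most $n^{\gamma}$, and let $\eps>0$ be fixed.
\begin{enumerate}
\item If $p\ge(1+\eps)p^*(H)$, then whp $G(n,p)$ contains a copy of $H$.
\item If $p\le(1-\eps)p^*(H)$, then whp $G(n,p)$ contains no copy of $H$.
\end{enumerate}
In particular, if one of $p_e(H)$, $q(H)$, $p_c(H)$ equals $n^{-\alpha+O(\gamma)}$, then the threshold is sharp and
$$
p_c(H)=(1+o(1))\,p^*(H).
$$
\end{theorem}

The last assertion follows from~\eqref{eq:KK} by applying the first two at constant multiples of $p_c(H)$. In a family of graphs whose exponent varies with a real parameter, such as the bounded degree triangulations of Vakhrushev and Zhukovskii~\cite{VZ}, the theorem applies at almost every value of the exponent.

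\subsection{When is the first moment exact?}
Clearly $p^*(H)\ge q(H)$. The next theorem compares the two.

\begin{theorem}\label{th:ratio}
Let $\alpha$, $\gamma$ and $H$ be as in Theorem~\ref{th:main}, and suppose that $q:=q(H)=n^{-\alpha+O(\gamma)}$. Then
$$
(1-o(1))\,q\le p_c(H)\le(5/4+o(1))\,q.
$$
If moreover $N(P,H)=o(\mu_P(q))$ for every fixed $n^{-\alpha}$-atom $P$ with at least one edge, then $p_c(H)=(1+o(1))q$. This is the case whenever the girth of $H$ tends to infinity.
\end{theorem}

One might expect that $p_c(H)=(1+o(1))q(H)$ for every $H$ at these exponents. This is false, so the factor $\Pi_p$ cannot be omitted.

\begin{theorem}\label{th:gap}
For every Diophantine $\alpha\in(2/3,3/4)$ there are $c>0$ and graphs $H$ of maximum degree at most $6$ with $q(H)=(1+o(1))n^{-\alpha}$ and $p_c(H)\ge(1+c)q(H)\ge(1+c)p_e(H)$ for all large $n$.
\end{theorem}

\begin{remark}\label{rk:necessary}
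Some restriction on the exponent is needed: a triangle factor has $p^*=\Theta(n^{-2/3})$ and $p_c=\Theta(n^{-2/3}(\ln n)^{1/3})$~\cite{JKV}. Dubroff~\cite{Dubroff} found non-spanning graphs with exponent $1/2$ and unbounded $p_c/q$. Some restriction on the degrees is needed as well. A spanning forest of $\lfloor n^\alpha\rfloor$ nearly equal stars has $p^*=q=O(n^{-\alpha})$, but $p_c=\Omega(n^{-\alpha}\ln n)$ because the centres must form a dominating set.
\end{remark}

\subsection{Proof strategy}
The main work is in the first part of Theorem~\ref{th:main}. It has three ingredients.

The first is a form of fragmentation that loses only a factor $1+\eps$. Fragmentation originates in~\cite{ALWZ,FKNP} and was adapted to spanning subgraphs in~\cite{KNP,Zh}. It is usually performed in rounds, each with a fresh random set. We use the minimal fragments and the encoding of Park and Pham~\cite{PP}, but we let a single random set grow continuously. A minimal fragment consists of pivotal elements. If the encoding shows that it is a small part of the pivotal set, then there are many pivotal elements, and Russo's formula~\cite{Russo} forces the fragments to shrink quickly. Differential inequalities of this kind are standard in percolation, see e.g.~\cite{AG}.

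The encoding requires $H$ to have few subgraphs $J$ for which $v(J)-\alpha e(J)$, the function used in~\cite{SS}, is small. In~\cite{Zh} such bounds come from regularity and expansion. Our second ingredient derives them from arithmetic. Approximate $\alpha$ by $a/b$, and let every edge distribute $a$ units between its ends so that no vertex receives more than $b$, as in Hakimi's orientation theorem~\cite{Hakimi}. For reasons of divisibility, a set of fewer than $a$ vertices cannot be filled exactly by whole edges. It follows that the subgraphs in question are essentially unions of large blocks.

This handles everything except the atoms of $H$, which may exhaust their supply in $\G$. We first place them on an auxiliary random family of copies, the \emph{cloud}; this is where $\Pi_p$ appears. The third ingredient removes the cloud. It plays the role of the couplings of Riordan and Heckel~\cite{Heckel,Rio22}, but the rest of $H$ has to stay in the same random graph. Given the union of $\G$ and the cloud, we sample two disjoint possible clouds. An embedding that uses the second needs only proper parts of members of the first, and sprinkling supplies these.

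The second part of Theorem~\ref{th:main} is a first moment argument conditioned on the numbers of small atoms, in the spirit of~\cite{RW}, and uses Janson's inequality.

\subsection{Organisation}
Section~\ref{sc:subgraphs} fixes the parameters and counts subgraphs. Section~\ref{sc:frag} proves the fragmentation lemma. The two parts of Theorem~\ref{th:main} are proved in Sections~\ref{sc:upper} and~\ref{sc:lower}, and Theorems~\ref{th:ratio} and~\ref{th:gap} in Section~\ref{sc:compare}. Section~\ref{sc:challenges} lists open problems.

\subsection{Notation}
Subgraphs need not be induced, and a graph is non-empty if it has a vertex. A set of edges is also viewed as a graph without isolated vertices. We write $(n)_k=n(n-1)\cdots(n-k+1)$ and $\emb(J,H)=\aut(J)N(J,H)$, so that $\rho(J)=\emb(J,H)/(n)_{v(J)}$. Neither side of~\eqref{eq:feasible} changes when isolated vertices are added to $J$. For a finite set $X$, the random set $X_t$ contains each element independently with probability $t$. Throughout, $n$ is large, and asymptotic estimates are uniform over the subgraphs involved.

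\section{Atoms and dense subgraphs}\label{sc:subgraphs}

\subsection{Parameters}
Fix a Diophantine $\alpha$ with its constant $\kappa$. The denominators of consecutive convergents of $\alpha$ satisfy $b_{i+1}\le1/\|b_i\alpha\|\le(2b_i)^\kappa$, and every second convergent is less than $\alpha$. So there are coprime positive integers $a,b$ with
$$
0<\alpha-a/b<b^{-2},\qquad(\ln\ln n)^2\le b\le(\ln\ln n)^{O(1)}.
$$
Set
$$
s:=b^2,\qquad r:=(2s)^{\kappa+2},\qquad\Lambda:=n^{1/r},\qquad\Delta:=n^{1/r^4},\qquad\zeta:=(\ln n)^{-4}.
$$
We choose $C$ in Theorem~\ref{th:main} so that $\gamma\le r^{-4}$. From now on $H$ has maximum degree at most $\Delta$. Since $r=(\ln\ln n)^{O(1)}$, each of $\Delta^{O(r)}$, $r^{O(r)}$ and $(\ln n)^{O(r)}$ is $\Lambda^{o(1)}$. In particular, there are $\Lambda^{o(1)}$ types of graphs with at most $r$ edges and no isolated vertices, and each has $\Lambda^{o(1)}$ subgraphs and automorphisms. We use these facts without comment.

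Call $p=n^{-\beta}$ \emph{admissible} if $\beta=\alpha+O(r^{-4})$. Constant multiples of admissible densities are admissible. Since $\|k\alpha\|\ge4s^2/r$ for $1\le k\le s$, an admissible $p$ satisfies
\begin{equation}\label{eq:margin}
|v-\beta k|\ge\frac{2s}r\quad\text{for all integers $v$ and $1\le k\le s$},\qquad\text{and}\qquad\frac1r\le\beta-\frac ab\le\frac2{b^2}.
\end{equation}
The sign of $v-\beta k$ is that of $v-\alpha k$. Hence the atoms with at most $s$ edges are the same for all admissible densities.

For any $p=n^{-\beta}<1$ put $\delta(J)=\delta_p(J):=v(J)-\beta e(J)$, so that $n^{v(J)}p^{e(J)}=n^{\delta(J)}$.

\begin{claim}\label{cl:atoms}
Let $0<p<1$.
\begin{enumerate}
\item If a graph $J$ shares a vertex with a $p$-atom $A\not\subset J$, then $\delta(J\cup A)<\delta(J)$. If $p$ is admissible and $e(A)\le s$, then $\delta(J\cup A)\le\delta(J)-1/r$.
\item The maximal $p$-atoms of any graph are vertex-disjoint induced subgraphs.
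\end{enumerate}
\end{claim}

\begin{proof}
We have $\delta(J\cup A)-\delta(J)=\delta(A)-\delta(J\cap A)<0$. As $A$ is connected, $J\cap A$ misses an edge of $A$, so~\eqref{eq:margin} gives the second assertion of (1).

Let $A,B$ be atoms with a common vertex, and let $J$ be a non-empty proper subgraph of $A\cup B$ that meets, say, $A$. By (1), $\delta(A\cup B)\le\delta(J\cup A)\le\delta(J)$, and one of the inequalities is strict. So $A\cup B$ is an atom. Finally, adding an edge between two vertices of an atom lowers its $\delta$ by $\beta$, and lowers that of a subgraph by at most $\beta$, so the result is again an atom.
\end{proof}

\subsection{Counting subgraphs}
Define
$$
\chi(J):=v(J)/a+b\,v(J)-a\,e(J).
$$
If $p$ is admissible and $J$ has no isolated vertices, then $\chi(J)=b\,\delta(J)+O(e(J)/b)$ by~\eqref{eq:margin}. Hence
\begin{equation}\label{eq:chi}
\zeta^{\chi(J)}\ge\exp\big(-4b\,\delta(J)\ln\ln n-o(e(J))\big).
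\end{equation}
In particular, $\zeta^{\chi(J)}\ge\ee^{-o(e(J))}$ when $\delta(J)\le2$ and $e(J)>s$.

\begin{lemma}\label{lm:count}
Let $\Gamma$ be a graph without isolated vertices such that $a\,e(J)\le b\,v(J)$ for all $J\subset\Gamma$. Then
$$
\sum_{J\subset\Gamma}\zeta^{\chi(J)}\le\exp(5\zeta\,e(\Gamma)),
$$
where the sum includes the empty graph.
\end{lemma}

\begin{proof}
By Hall's theorem, every edge can distribute $a$ indivisible units between its ends so that each vertex receives at most $b$ units. The \emph{slack} of a vertex is $b$ minus what it receives. Call an edge \emph{split} if it gives something to both ends. The components of the spanning subgraph formed by the split edges are the \emph{blocks}. Fix a spanning tree of split edges in each block.

Every edge gives either $0$ or $a$ units to a block $B$. If $v(B)<a$, then $b\,v(B)$ is not divisible by $a$, so the total slack of $B$ is at least $1$.

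Let $J\subset\Gamma$ have vertex set $U$. Then $b\,v(J)-a\,e(J)$ is the total slack of $U$ plus the number of units that $U$ receives from edges outside $J$. Also, $U$ contains at most $v(J)/a$ blocks with $a$ or more vertices. Therefore $\chi(J)$ is at least the sum of the following three numbers: the number of blocks contained in $U$, the number of tree edges with exactly one end in $U$, and the number of edges of $\Gamma[U]$ missing from $J$.

For a fixed $U$, summing over the missing edges gives a factor of at most $(1+\zeta)^{e(\Gamma)}$. The remaining sum over $U$ is a product over blocks. A subset of a block is determined up to complementation by the tree edges that leave it. So the block $B$ contributes
$$
1+\zeta+2\big((1+\zeta)^{v(B)-1}-1\big)\le(1+\zeta)^{2v(B)}.
$$
The total is at most $(1+\zeta)^{2v(\Gamma)+e(\Gamma)}$, and $v(\Gamma)\le2e(\Gamma)$.
\end{proof}

\section{Fragmentation: arbitrary families}\label{sc:frag}

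\begin{lemma}\label{lm:frag}
Let $\bS$ be a random subset of a finite set $X$, always of size at most $\ell$, where $\ell\ge1$. Let $\cF$ be the family of sets that contain a possible value of $\bS$. Let $0<\eta\le\eps/2$ and $0<p<\ee^{-2\eps}$. Suppose that
\begin{equation}\label{eq:gain}
\sum_{T\subset Q}\Prob(T\subset\bS)\,p^{-|T|}\le\ee^{\eta|Q|}
\end{equation}
for every set $Q$ contained in a possible value of $\bS$. Then, with $L:=\ln(4\ell)$,
$$
\Prob\big(X_{\ee^{2\eps}p}\notin\cF\big)\le2\ell L\exp\Big(-\frac{\eps^2}{4\eta L}\Big).
$$
\end{lemma}

We shall apply the lemma with $\ell=n^2$, fixed $\eps$ and $\eta\le(\ln n)^{-3}$. The bound is then less than $1/n$.

\begin{proof}
For $Y\in\cF$ let $\Piv(Y):=\{x\in Y:Y\setminus\{x\}\notin\cF\}$. This set lies in every member of $\cF$ contained in $Y$, so~\eqref{eq:gain} applies to it.

Fix a possible value $S$ of $\bS$ and a set $W\subset X$. Call $T\subset S$ a \emph{fragment} if $W\cup T\in\cF$. With $\theta:=1/(2\ell)$, put
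$$
Z(W):=\sum_{T\text{ a fragment}}\theta^{|T|},\qquad
\Phi(W):=\ln\frac{(1+\theta)^{|S|}}{Z(W)},\qquad
I(W):=\sum_{x\in W}\big(\Phi(W\setminus\{x\})-\Phi(W)\big).
$$
If $W\in\cF$, then $\Phi(W)=0$. Otherwise $\theta^{|T|}\le Z(W)\le(1+\theta)^{|S|}-1$ for every fragment $T$. Since $(1+\theta)^{|S|}\le\ee^{1/2}$, we get
\begin{equation}\label{eq:Phi}
\tfrac12\,\mathbf 1_{W\notin\cF}\le\Phi(W)\le L|T|\qquad\text{for every fragment }T.
\end{equation}

\emph{A minimal fragment with few pivotal elements.} Choose a fragment $\mathbf R$ with probability $\theta^{|\mathbf R|}/Z(W)$. A fragment that is not inclusion-minimal is obtained from another fragment by adding one element. So $\mathbf R$ is minimal with probability at least $1-\ell\theta=1/2$. A minimal fragment is disjoint from $W$. For $x\in W$ we thus have
\begin{align*}
\Phi(W\setminus\{x\})-\Phi(W)&=-\ln\Prob\big((W\setminus\{x\})\cup\mathbf R\in\cF\big)\\
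&\ge\Prob\big(\mathbf R\text{ is minimal and }x\in\Piv(W\cup\mathbf R)\big).
\end{align*}
Summing over $x$, we find a minimal fragment $T^*=T^*(S,W)$ with
\begin{equation}\label{eq:fewpiv}
|\Piv(W\cup T^*)|\le2I(W)+|T^*|.
\end{equation}

\emph{Encoding.} Let $\ee^\eps p\le t\le\ee^{2\eps}p$, and let $\W=X_t$ be independent of $\bS$. If $T$ is a minimal fragment and $Y=W\cup T$, then $T\subset S\cap\Piv(Y)$, $W=Y\setminus T$, and $\Prob(\W=W)\le t^{-|T|}\Prob(\W=Y)$. Therefore
$$
\E\,\ee^{\eps|T^*|-\eta|\Piv(\W\cup T^*)|}
\le\sum_{Y\in\cF}\Prob(\W=Y)\,\ee^{-\eta|\Piv(Y)|}\sum_{T\subset\Piv(Y)}\Prob(T\subset\bS)\Big(\frac{\ee^\eps}t\Big)^{|T|}\le1.
$$
By Jensen's inequality and~\eqref{eq:fewpiv}, $\eps\,\E|T^*|\le\eta\,(2\E I(\W)+\E|T^*|)$. Hence $\E|T^*|\le(4\eta/\eps)\E I(\W)$.

\emph{The differential inequality.} Let $f(t):=\E\Phi(\W)$, the expectation being over $\bS$ and $\W$. Russo's formula gives $\E I(\W)=-tf'(t)$. Together with~\eqref{eq:Phi}, this yields
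$$
f(t)\le-\frac{4\eta L}\eps\,tf'(t)\qquad\text{for }\ee^\eps p\le t\le\ee^{2\eps}p.
$$
As $f\le\ell L$, we get $f(\ee^{2\eps}p)\le\ell L\exp(-\eps^2/(4\eta L))$. The first inequality in~\eqref{eq:Phi} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{th:main}: the upper bound}\label{sc:upper}

Fix $\eps\in(0,1)$. Let $p_0$ be admissible and let $H$ be $p_0$-feasible. We prove that whp $G(n,\ee^{4\eps}p_0)$ contains a copy of $H$. By the monotonicity of feasibility, this gives the first part of Theorem~\ref{th:main}.

In this section $p:=\ee^\eps p_0=n^{-\beta}$, and $\delta$ and $\mu$ refer to $p$. By~\eqref{eq:feasible},
\begin{equation}\label{eq:spread}
\emb(J,H)\le\ee^{-\eps e(J)}n^{\delta(J)}\qquad\text{for every graph }J.
\end{equation}
In particular, $\delta\ge0$ on the subgraphs of $H$.

\subsection{Pieces and the cloud}
A \emph{piece} is a maximal $(\Lambda p)$-atom of $H$ with at least one edge. By Claim~\ref{cl:atoms}, the pieces are vertex-disjoint and induced. Let $\cP$ be the set of their isomorphism types, and let $H'$ be the set of edges of $H$ that lie in no piece. Since $\delta_{\Lambda p}(J)=\delta(J)+e(J)/r$, every $P\in\cP$ satisfies
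\begin{equation}\label{eq:piece}
\delta(P)<\delta(P')-\frac{e(P)-e(P')}r\le\delta(P')-\frac1r\qquad\text{for every non-empty }P'\subsetneq P.
\end{equation}
Taking a single vertex as $P'$ gives $e(P)<r$ and $\mu_P\le n/\Lambda$. Also $\mu_P\ge(\ln n)^2$. This follows from~\eqref{eq:spread} if $e(P)>s$, and from~\eqref{eq:margin} and $\delta(P)\ge0$ otherwise.

The \emph{cloud} $\cK$ is a random family of subgraphs of $K_n$. It contains every copy of every $P\in\cP$ independently with probability $p^{e(P)}/(1+p^{e(P)})$. Let $M_P:=\lceil\ee^{-\eps/2}\mu_P\rceil$.

\begin{claim}\label{cl:cloud}
Whp $\cK$ contains a family $\cD$ of vertex-disjoint graphs with exactly $M_P$ members of each type $P\in\cP$.
\end{claim}

\begin{proof}
By Chernoff's inequality, whp $\cK$ has at least $\ee^{-\eps/4}\mu_P$ members of each type $P$. The expected number of members of type $P$ that meet another member is at most $\mu_P\sum_{P'\in\cP}\mu_{P'}r^2/n\le\Lambda^{-1+o(1)}\mu_P$. By Markov's inequality, whp this number is at most $\Lambda^{-1/2}\mu_P$ for every $P$.
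\end{proof}

Call a graph $G$ on $[n]$ \emph{$j$-good} if some bijection $[n]\to[n]$ maps every piece with more than $j$ edges onto a member of $\cK$, and maps all other edges of $H$ into $G$. An $r$-good graph contains a copy of $H$. In the next two lemmas, the random graphs are independent of each other and of $\cK$.

\begin{lemma}\label{lm:start}
Whp $\G\sim G(n,\ee^{2\eps}p)$ is $0$-good.
\end{lemma}

\begin{lemma}\label{lm:erase}
Let $1\le j\le r$ and $p\le t<1$. If $\G\sim G(n,t)$ and $\G'\sim G(n,\ee^2\zeta p)$, then
$$
\Prob(\G\cup\G'\text{ is $j$-good})\ge\Prob(\G\text{ is $(j-1)$-good})-2\zeta.
$$
\end{lemma}

Since $r\zeta=o(1)$, Lemma~\ref{lm:start} and $r$ applications of Lemma~\ref{lm:erase} show that $G(n,\ee^{3\eps}p)$ is whp $r$-good, as required. It remains to prove the two lemmas.

\subsection{Embedding onto the cloud: proof of Lemma~\ref{lm:start}}
Fix a family $\cD$ as in Claim~\ref{cl:cloud}, and let $D$ be its union. Then $v(D)\le n\Lambda^{-1+o(1)}$. We construct a random bijection $\phi:V(H)\to[n]$ in three steps.
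\begin{enumerate}
\item Map the pieces onto distinct members of $\cD$ of the same type, choosing the members and the isomorphisms uniformly. This is possible since $N(P,H)\le M_P$ by~\eqref{eq:spread}. Call these members \emph{used}, and call the vertices of the other members \emph{spare}.
\item For each spare vertex in turn, choose its preimage uniformly among the vertices of $H$ at distance more than $2r$ from all pieces and from all earlier choices. At most $v(D)\Delta^{2r+1}=o(n)$ vertices are excluded at any time.
\item Match the remaining $n_0:=n-v(D)$ vertices uniformly.
\end{enumerate}
Suppose that $U\subset V(H)$ consists of $k_P$ pieces of each type $P$ and of $u$ vertices outside the pieces. Then any given map on $U$ agrees with $\phi$ with probability at most
\begin{equation}\label{eq:prob}
\frac{\ee^{o(u)}}{(n)_u\prod_{P}(M_P)_{k_P}\aut(P)^{k_P}}.
\end{equation}
Indeed, each choice in the second step has conditional probability at most $(1+o(1))/n$, and for the third step we have $(n)_i/(n_0)_i\le\binom n{n_0}^{i/n_0}=\ee^{o(i)}$ whenever $i\le n_0$.

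We apply Lemma~\ref{lm:frag} to $\bS:=\phi(H')$. A graph that contains a possible value of $\bS$ is $0$-good, so it suffices to verify~\eqref{eq:gain} with $\eta=(\ln n)^{-3}$. Fix a possible value $\phi_0$ of $\phi$ and a set $Q\subset\phi_0(H')$. No edge of $Q$ lies in $D$, because pieces are induced and preimages of spare vertices are non-adjacent. Let $\Gamma$ be the union of $Q$ and all members of $\cD$ that share a vertex with $Q$. Then $e(\Gamma)\le3r|Q|$.

\begin{claim}\label{cl:density}
Every $J\subset\Gamma$ satisfies $a\,e(J)\le b\,v(J)$.
\end{claim}

\begin{proof}
By~\eqref{eq:margin} it is enough to prove $\delta(J)\ge-e(J)/r$. Here spare vertices are those of $\phi_0$. Let $J_1$ be the graph on $V(J)$ formed by the edges of $J$ in $\phi_0(H)$. Let $J_2$ be the graph on the spare vertices of $J$ formed by the other edges of $J$. For a component $C$ of $J_1$, let $z(C)$ be its number of spare vertices. Then
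$$
\delta(J)=\delta(J_2)+\sum_C\big(\delta(C)-z(C)\big).
$$
All components of $J_1$ and $J_2$ are isomorphic to subgraphs of $H$, so they have $\delta\ge0$. It remains to check that $\delta(C)-z(C)\ge-e(C)/r$ for each $C$.

If $z(C)\ge2$, then $C$ contains a path of length $r$ from each of its spare vertices, and these paths are disjoint. Hence $z(C)\le e(C)/r$. The same inequality holds if $z(C)=0$, or if $z(C)=1$ and $e(C)\ge r$. In the remaining case $z(C)=1$ and $\phi_0^{-1}(C)$ meets no piece. Among the non-empty subgraphs of $C$ that minimise $\delta_{\Lambda p}$, take an inclusion-minimal one. It is connected, since $\delta_{\Lambda p}\ge0$ on its components, so it is a $(\Lambda p)$-atom. It must then be a single vertex. Thus $\delta(C)+e(C)/r\ge1$.
\end{proof}

Let $T\subset Q$. When $T\subset\bS$, let $\overline T$ be the union of $T$ and the members of $\cD$ that are used by $\phi$ and share a vertex with $T$. This is a subgraph of both $\Gamma$ and $\phi(H)$, and $T$ is the set of its edges outside $D$. So the left-hand side of~\eqref{eq:gain} equals $\sum_Bw(B)$, where $B$ ranges over subgraphs of $\Gamma$ and
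$$
w(B):=p^{-|T|}\,\Prob(T\subset\bS,\ \overline T=B),\qquad T:=E(B)\setminus E(D).
$$
We shall prove that
\begin{equation}\label{eq:goal}
w(B)\le\zeta^{\chi(B)}.
\end{equation}
Lemma~\ref{lm:count} and Claim~\ref{cl:density} then bound the sum by $\exp(15r\zeta|Q|)$, which gives~\eqref{eq:gain}.

Let $w(B)>0$, and let $B$ contain $k_P$ members of $\cD$ of type $P$ and $u$ other vertices. On the event in the definition of $w(B)$, the map $\phi^{-1}$ embeds $B$ into $H$. It takes these members onto pieces, and the other $u$ vertices outside the pieces. By~\eqref{eq:prob},
\begin{equation}\label{eq:w}
w(B)\le\frac{\ee^{o(u)}\emb(B,H)}{p^{|T|}\,(n)_u\prod_P(M_P)_{k_P}\aut(P)^{k_P}}.
\end{equation}
Note also that $n^{\delta(B)}=n^up^{|T|}\prod_P(\mu_P\aut(P))^{k_P}$. We bound $w(B)$ in two ways.

\emph{First bound.} Every $P\in\cP$ is a $p_0$-atom with $\mu_P(p_0)\le M_P$. So $p_0$-feasibility gives
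$$
\emb(B,H)\le(n)_u\,n^{v(B)-u}\,p_0^{e(B)}\prod_{P\in\cP}\pi(k_P,M_P).
$$
Since $(M_P)_{k_P}=M_P^{k_P}\pi(k_P,M_P)$, the falling factorials in~\eqref{eq:w} cancel, and
\begin{equation}\label{eq:first}
w(B)\le\ee^{o(u)-\eps e(B)}\prod_P(\mu_P/M_P)^{k_P}\le\ee^{-\eps e(B)/3}.
\end{equation}

\emph{Second bound.} Using $(m)_k\ge(m/\ee)^k$ in~\eqref{eq:w}, we get
$$
w(B)\le\ee^{O(e(B))}\prod_C\emb(C,H)\,n^{-\delta(C)},
$$
where $C$ ranges over the components of $B$. We claim that $\emb(C,H)n^{-\delta(C)}\le\Delta^{e(C)}y(C)$, where
$$
y(C):=\begin{cases}
n^{1-\delta(C)}&\text{if }\delta(C)\ge2,\\
1&\text{if }\delta(C)<2\text{ and }e(C)>s,\\
1/\Lambda&\text{if }\delta(C)<2\text{ and }e(C)\le s.
\end{cases}
$$
The first case holds because $\emb(C,H)\le n\Delta^{e(C)}$, and the second by~\eqref{eq:spread}. For the third, note that $C$ contains an edge of $T$. So it is isomorphic to a subgraph of $H$ that lies in no piece, and it is not a $(\Lambda p)$-atom. Hence some non-empty $C'\subsetneq C$ has $\delta(C)-\delta(C')\ge-s/r$. By~\eqref{eq:margin} this forces $\delta(C)-\delta(C')\ge1/r$. Therefore
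$$
\emb(C,H)\le\Delta^{e(C)}\emb(C',H)\le\Delta^{e(C)}n^{\delta(C)}/\Lambda,
$$
as claimed. We conclude that
\begin{equation}\label{eq:second}
w(B)\le\prod_C\Delta^{2e(C)}y(C).
\end{equation}

Let $\tau:=r^3/\ln n=o(1)$, so that $\Delta^\tau=\ee^{1/r}$, $\Lambda^\tau=\ee^{r^2}$ and $n^\tau=\ee^{r^3}$. Multiplying~\eqref{eq:first} raised to the power $1-\tau$ by~\eqref{eq:second} raised to the power $\tau$ gives
$$
w(B)\le\prod_C\ee^{-\eps e(C)/4}\,y(C)^\tau.
$$
In the first and third cases, $y(C)^\tau\le\exp(-r^2\delta(C)/2)\le\exp(-4b\,\delta(C)\ln\ln n)$. In the second case, $b\,\delta(C)\ln\ln n=o(e(C))$. By~\eqref{eq:chi}, each factor is at most $\zeta^{\chi(C)}$. Since $\chi$ is additive over components, this proves~\eqref{eq:goal} and Lemma~\ref{lm:start}.\qed

\subsection{Removing the cloud: proof of Lemma~\ref{lm:erase}}
Let $\cK_j$ and $\cK_{>j}$ consist of the members of $\cK$ with exactly $j$ edges and with more than $j$ edges. Put $\mathbf Y:=\G\cup\bigcup\cK_j$.

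\emph{Two disjoint clouds.} Condition on $\mathbf Y$, and let $K\subset\mathbf Y$ be a copy of a type in $\cP$ with $j$ edges. Condition also on which other copies belong to $\cK_j$, and let $i\le j$ be the number of edges of $K$ that they do not cover. If $K\notin\cK_j$, these $i$ edges must lie in $\G$. If $K\in\cK_j$, they are unconstrained. So the conditional odds of $K\in\cK_j$ are $p^j/t^i\le1$.

Revealing the copies one at a time, we see that, given $\mathbf Y$, the family $\cK_j$ can be coupled to lie inside a uniformly random family $\mathcal U$ of copies. The complement of $\mathcal U$ is uniformly random too. Hence there is a coupling of $(\G,\cK_j)$ with a pair $(\widetilde\G,\widetilde\cK_j)$ of the same distribution, independent of $\cK_{>j}$, in which
$$
\widetilde\G\cup\bigcup\widetilde\cK_j=\mathbf Y\qquad\text{and}\qquad\cK_j\cap\widetilde\cK_j=\varnothing.
$$

Let $\mathcal E$ be the event that $\widetilde\G$ is $(j-1)$-good for the cloud $\widetilde\cK_j\cup\cK_{>j}$. Then $\Prob(\mathcal E)=\Prob(\G\text{ is $(j-1)$-good})$. On $\mathcal E$, choose a bijection $\phi$ that witnesses it. Let $H_j$ be the set of edges of $H$ outside the pieces with more than $j$ edges, and put $\mathbf T:=\phi(H_j)\setminus\G$. Then $\G\cup\mathbf T$ is $j$-good. Since $\phi(H_j)\subset\mathbf Y$, we have $\mathbf T\subset\bigcup\cK_j$.

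Moreover, \emph{$\mathbf T$ contains no member of $\cK_j$.} Indeed, if $K\in\cK_j$ lies in $\phi(H_j)$, then $\phi^{-1}(K)$ is a $(\Lambda p)$-atom, so it lies in a piece. This piece has at most $j$ edges, and therefore equals $\phi^{-1}(K)$. But then $K\in\widetilde\cK_j$, a contradiction.

\emph{The set $\mathbf T$ is spread.} We show that every set $A$ of edges satisfies
\begin{equation}\label{eq:Tspread}
\Prob(\mathcal E,\ A\subset\mathbf T\mid\G,\cK_{>j})\le(\zeta^3p)^{|A|}.
\end{equation}
We may assume that $A$ lies in a copy of $H$. If $A\subset\mathbf T$, then $A$ has a partition whose parts are proper subsets of distinct members of $\cK_j$. The family $\cK_j$ is independent of $(\G,\cK_{>j})$. So the left-hand side of~\eqref{eq:Tspread} is at most $p^{|A|}\Sigma(A)$, where
$$
\Sigma(A):=\sum_{\text{partitions of }A}\ \prod_{\text{parts }B}\sigma(B),\qquad\sigma(B):=\sum_{K\supsetneq B}p^{\,j-|B|},
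$$
and $K$ ranges over the copies in $K_n$ of the types in $\cP$ with $j$ edges.

Fix an edge $f\in A$, and consider the pairs $(B,K)$ with $f\in B\subset A$ and $B\subsetneq K$. Such a pair is specified by a type $P$, a proper subgraph $J\subset P$ without isolated vertices, an embedding of $J$ into $A$ that covers $f$, and the images of the other vertices of $P$. There are $\Lambda^{o(1)}$ choices for $P$, for $J$, for the component $J_1$ of $J$ that covers $f$, and for the embedding of $J_1$. By~\eqref{eq:spread}, the rest of $J$ has at most $n^{\delta(J)-\delta(J_1)}$ embeddings. The other vertices of $P$ and the weight $p^{j-|B|}$ contribute at most $n^{\delta(P)-\delta(J)}$. Since $n^{\delta(P)-\delta(J_1)}\le1/\Lambda$ by~\eqref{eq:piece},
$$
\sum_{B:\ f\in B\subset A}\sigma(B)\le\Lambda^{-1+o(1)}\le\zeta^{3r}.
$$
Now $\Sigma(A)=\sum_{B\ni f}\sigma(B)\Sigma(A\setminus B)$, and $\sigma(B)=0$ unless $|B|<r$. Induction on $|A|$ gives $\Sigma(A)\le\zeta^{3|A|}$, which proves~\eqref{eq:Tspread}.

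\emph{Sprinkling.} With probability at least $\Prob(\mathcal E)-\zeta$ we have $\Prob(\mathcal E\mid\G,\cK_{>j})\ge\zeta$. Fix such $\G$ and $\cK_{>j}$, and let $\bS$ have the conditional distribution of $\mathbf T$ given these and $\mathcal E$. By~\eqref{eq:Tspread}, $\Prob(A\subset\bS)\le(\zeta^2p)^{|A|}$ for all $A$. So~\eqref{eq:gain} holds with $\zeta p$ in place of $p$ and with $\eta=\zeta$. By Lemma~\ref{lm:frag} with $\eps=1$, the graph $\G'$ contains a possible value of $\bS$ with probability at least $1-\zeta$. In that case $\G\cup\G'$ is $j$-good.\qed

\section{Proof of Theorem~\ref{th:main}: the lower bound}\label{sc:lower}

In this section $p$ is admissible, $\eps>0$ is fixed, and $p':=\ee^\eps p$. We write $\delta=\delta_p$, $\mu_J=\mu_J(p)$ and $\mu'_J=\mu_J(p')$. The letter $J$ denotes a non-empty subgraph of $H$ without isolated vertices.

\subsection{The correction factor}
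Let $\psi(x):=(1-x)\ln(1-x)+x$, so that $\psi(x)\le x^2$ on $[0,1)$. Comparing a sum with an integral gives
\begin{equation}\label{eq:pi}
-\ln\pi(k,\mu)\le\mu\,\psi(k/\mu)\le k^2/\mu\qquad\text{for }0\le k<\mu.
\end{equation}
For a given $J$ and a $p'$-atom $P$ with at least one edge, put $k_P:=N(P,J)$ and $x_P:=k_P/\mu'_P$. Let $\cA(J)$ be the set of types $P$ with $e(P)\le s$ and $x_P\ge\Lambda^{-1/4}$. Only these types matter in $\Pi_{p'}(J)$.

\begin{claim}\label{cl:correction}
Suppose that
\begin{equation}\label{eq:weak}
N(J,H)\le\ee^{o(e(J))}\mu_J\qquad\text{uniformly over }J.
\end{equation}
Then, for every $J$, we have $x_P\le\ee^{-(\eps-o(1))e(P)}$ for all $P$, and
$$
\sum_{P\in\cA(J)}k_P\,e(P)\le(1+o(1))\,e(J),\qquad
-\ln\Pi_{p'}(J)\le\sum_{P\in\cA(J)}\mu'_P\psi(x_P)+o(e(J)).
$$
\end{claim}

\begin{proof}
The bound on $x_P$ is immediate. Let $P\in\cA(J)$. Discard a copy $K$ of $P$ in $J$ if it shares an edge with an atom $K'\subset J$ that has at most $s$ edges and is not contained in $K$. Then $\delta(K\cup K')\le\delta(P)-1/r$ by Claim~\ref{cl:atoms}. Applying~\eqref{eq:weak} to each type of $K\cup K'$, we see that at most $\Lambda^{-1+o(1)}\mu_P=o(k_P)$ copies are discarded. The remaining copies, of all types in $\cA(J)$, are edge-disjoint. This proves the first displayed inequality.

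By~\eqref{eq:pi}, it remains to prove that $\sum_{P\notin\cA(J)}k_Px_P=o(e(J))$. The graph $J$ has at most $\Lambda^{o(1)}e(J)$ connected subgraphs with at most $s$ edges. So the types with $e(P)\le s$ contribute at most $\Lambda^{-1/4+o(1)}e(J)$.

Now let $K\subset J$ be a $p'$-atom with more than $s$ edges. Then $\delta_{p'}(K)<1$. By~\eqref{eq:weak} this implies $e(K)=O(\ln n)$, and by~\eqref{eq:chi} it implies $x_K\le\zeta^{\chi(K)}$. The atom $K$ lies in a maximal $p'$-atom $\Gamma$ of $J$, which also has $O(\ln n)$ edges. By~\eqref{eq:weak} we have $\delta_{p'}\ge0$ on the subgraphs of $\Gamma$, so Lemma~\ref{lm:count} applies. The atoms $K$ inside $\Gamma$ thus contribute at most $\exp(5\zeta e(\Gamma))-1=o(1)$. By Claim~\ref{cl:atoms}, there are at most $e(J)$ such graphs $\Gamma$.
\end{proof}

\subsection{A conditioned first moment}
Let $\G\sim G(n,p)$. Suppose that, along a subsequence, $\G$ contains a copy of $H$ with probability at least a constant $c>0$. We show that $H$ is then $p'$-feasible. As $\eps$ is arbitrary, this gives the second part of Theorem~\ref{th:main}.

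By Markov's inequality, $N(J,H)\le\mu_J/c$ for every $J$. If $e(J)\le s$, this and~\eqref{eq:margin} give $\delta(J)\ge1/r$. For such $J$, the usual second moment computation gives
$$
\operatorname{Var}N(J,\G)\le\Lambda^{o(1)}\mu_J^2\max_{J'\subset J,\ e(J')\ge1}n^{-\delta(J')}\le\Lambda^{-1+o(1)}\mu_J^2.
$$
So, by Chebyshev's inequality, the event
$$
\mathcal E:=\big\{N(J,\G)\le(1+\Lambda^{-1/3})\mu_J\text{ for all $J$ with }e(J)\le s\big\}
$$
holds whp. With probability at least $c/2$, the event $\mathcal E$ holds and $\G$ contains a copy of $H$. Hence $N(J,H)\le(1+o(1))\mu_J$ when $e(J)\le s$, and~\eqref{eq:weak} holds.

If $e(J)\le s$, then $\rho(J)\le(1+o(1))p^{e(J)}$. Also $\cA(J)=\varnothing$, because $k_P\le2^s$ and $\mu_P\ge\Lambda^{1-o(1)}$ for $P\subset J$. By Claim~\ref{cl:correction}, such $J$ satisfy~\eqref{eq:feasible} at $p'$.

Let $e(J)>s$, and fix a copy $J_0$ of $J$ in $K_n$. All sums and products below are over $P\in\cA(J)$. By Claim~\ref{cl:correction}, each $x_P$ is bounded away from $1$, and
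\begin{equation}\label{eq:summu}
\sum\mu_P\le\Lambda^{1/4}\sum k_P\le2\Lambda^{1/4}e(J).
\end{equation}
Let $N_P$ count the copies of $P$ in $\G$ that share no edge with $J_0$. Since $e(J_0)\le n\Delta$, we have $\E N_P\ge(1-1/\Lambda)\mu_P$. Mark each copy of $P$ in $K_n$ independently with probability $x_P$. Janson's inequality~\cite[Theorem~2.18]{JLR}, applied to the marked copies, states that
$$
\E\prod(1-x_P)^{N_P}=\Prob(\text{no marked copy is counted})\le\exp\Big(-\sum x_P\E N_P+\Xi\Big),
$$
where $\Xi$ is the sum of $p^{e(K\cup K')}$ over pairs of distinct copies $K,K'$ of types in $\cA(J)$ with a common edge. By Claim~\ref{cl:atoms}, $\Xi\le\Lambda^{-1+o(1)}\sum\mu_P$.

The variables $N_P$ are independent of the event $J_0\subset\G$. If this event and $\mathcal E$ both hold, then $N_P\le(1+\Lambda^{-1/3})\mu_P-k_P$. Markov's inequality and~\eqref{eq:summu} now give
$$
\ln\Prob(\mathcal E\mid J_0\subset\G)\le\sum\Big(k_P\ln(1-x_P)+\mu_P\big(-\ln(1-x_P)-x_P\big)\Big)+o(e(J)).
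$$
The coefficient of $\mu_P$ is non-negative, so we may replace $\mu_P$ by $\mu'_P$. Since $k_P=x_P\mu'_P$, the summand becomes $-\mu'_P\psi(x_P)$. By Claim~\ref{cl:correction},
$$
\Prob(\mathcal E\mid J_0\subset\G)\le\ee^{o(e(J))}\,\Pi_{p'}(J).
$$
A graph that contains $H$ has at least $N(J,H)$ copies of $J$. Therefore
$$
\frac c2\,N(J,H)\le\E\big[N(J,\G)\mathbf 1_{\mathcal E}\big]\le N(J,K_n)\,p^{e(J)}\,\ee^{o(e(J))}\,\Pi_{p'}(J).
$$
As $e(J)>s\to\infty$, we obtain $\rho(J)\le(p')^{e(J)}\Pi_{p'}(J)$. So $H$ is $p'$-feasible, and the proof of Theorem~\ref{th:main} is complete.\qed

\section{Comparison with the expectation threshold}\label{sc:compare}

\subsection{Proof of Theorem~\ref{th:ratio}}
By Theorem~\ref{th:main} and since $p^*(H)\ge q$, it suffices to bound $p^*(H)$ from above. Condition~\eqref{eq:weak} holds at $p=q$. With $p'=\ee^\eps q$, Claim~\ref{cl:correction} and~\eqref{eq:pi} give
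$$
-\ln\Pi_{p'}(J)\le\Big(\max_{P\in\cA(J)}\frac{x_P}{e(P)}+o(1)\Big)e(J).
$$
Since $\rho(J)\le\ee^{-\eps e(J)}(p')^{e(J)}$, the graph $H$ is $p'$-feasible if the bracket is at most $\eps$ for every $J$.

A tree with an edge has $\delta>1$, so every atom with an edge contains a cycle. The maximum is thus at most $\ee^{-3\eps}/3+o(1)$. For $\eps=\ln(5/4)>0.22$ this is less than $0.18$, which proves the first assertion. Under the additional hypothesis, $x_P=o(1)$ for each fixed $P$, while always $x_P\le1$. The maximum is then $o(1)$ for every fixed $\eps>0$, so $p^*(H)=(1+o(1))q$. If the girth tends to infinity, then $N(P,H)=0$ for every fixed atom $P$ with an edge and all large $n$.\qed

\subsection{Proof of Theorem~\ref{th:gap}}
We attach a sparse graph to half as many triangles as $\G$ is expected to have. Let $p=n^{-\alpha}$, $d:=\delta(K_3)=3-3\alpha\in(\alpha,1)$ and $m:=\lfloor n^d/12\rfloor$. Choose $\xi>0$ with $(1+\xi)\alpha<d$; then $\xi<1/2$.

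There are $c_0>0$ and a graph $R$ with $m$ vertices, at least $1.9m$ edges and maximum degree at most $4$, in which any $t$ vertices with $2\le t\le c_0m$ span at most $(1+\xi)(t-1)$ edges. Indeed, in a random $4$-regular graph whp any $t\le c_0m$ vertices span at most $(1+\xi/2)t$ edges~\cite[Theorem~4.16]{HLW}, and it remains to delete an edge from each cycle shorter than a large constant. Note that $R$ has no triangles.

Let $H_i$ consist of the first $i$ edges of $R$ and of $m$ disjoint triangles, each containing exactly one vertex of $R$. Call a connected subgraph $C\subset H_i$ with at least one edge \emph{light} if it has $t\le c_0m$ vertices of $R$. Then
\begin{equation}\label{eq:light}
\emb(C,H_i)\le\ee^{-\Omega(e(C))}n^{\delta(C)}.
\end{equation}
For $t\ge2$ this holds because $\delta(C)\ge td-\alpha(1+\xi)(t-1)=d+\Omega(t)$, $e(C)=O(t)$ and $\emb(C,H_i)\le3m\cdot6^{e(C)}$. For $t\le1$, either $C$ is a short path with $\delta(C)>1$, or it is a triangle with $6m\le n^d/2$ embeddings. Since $(n)_v=n^v\ee^{-o(v)}$ for $v\le3m$, every $J\subset H_i$ whose components are all light has $\rho(J)\le p^{e(J)}$.

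In particular $q(H_0)\le p$. On the other hand $q(H_{e(R)})>p$, since $dm-\alpha e(R)<0$. Let $H:=H_i$ for the least $i$ with $q(H_i)>p$. Let $J\subset H$ have no isolated vertices and satisfy $\rho(J)>p^{e(J)}$. It has a component that is not light, so $e(J)=\Theta(m)$. Since
$$
\emb(J,H_i)\le\emb(J,H_{i-1})+\sum_{f\in E(J)}\emb(J-f,H_{i-1}),
$$
we have $\rho(J)\le(1+e(J)/p)\,p^{e(J)}$. It follows that $q(H)=(1+o(1))p$.

Let $J'$ be the union of the components of $J$ that are not light. There are at most $1/c_0$ of them, so $\emb(J',H)=\ee^{O(m)}$. Together with~\eqref{eq:light} and $\rho(J)>p^{e(J)}$, this gives $\delta(J')\le o(m)$. If $J'$ meets one of the $m$ triangles without containing it, then adding this triangle lowers $\delta$ by at least $1-d$. But $\delta\ge-\alpha$ on the subgraphs of $H$, because $q(H_{i-1})\le p$. So $J'$ contains all but $o(m)$ of the triangles that it meets, and $N(K_3,J)\ge c_0m/2$.

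For $p\le p'\le2p$, the triangle is a $p'$-atom with $\mu_{K_3}(p')=O(m)$. Hence $\Pi_{p'}(J)\le\ee^{-\Omega(m)}$. As $e(J)\le5m$, the graph $J$ violates~\eqref{eq:feasible} at $p'=(1+2c)p$ for a small constant $c>0$. So $p^*(H)\ge(1+2c)p$, and Theorem~\ref{th:main} completes the proof.\qed

\section{Remaining challenges}\label{sc:challenges}

Theorem~\ref{th:main} does not cover rational exponents, which include the exponent $2/d$ of the regular graphs in~\cite{Zh}. By Remark~\ref{rk:necessary} the formula fails there in general, and a complete answer would have to be of a different kind. For example, the threshold for $n/6$ disjoint triangles is governed by the largest matching in a sparse random $3$-uniform hypergraph. It would be interesting to characterise the graphs with a rational exponent for which $p_c(H)=(1+o(1))p^*(H)$.

We used the Diophantine condition only for subgraphs with $(\ln\ln n)^{O(1)}$ edges. For spanning graphs some condition at this scale seems necessary, since a subgraph with $O(\ln\ln n)$ edges may fail to cover every vertex of $\G$. When many vertices are left unused, we expect irrationality to suffice.

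\begin{conjecture}
Let $\alpha\in(0,1)$ be irrational and let $\eps>0$. If $H$ has bounded degree, at most $(1-\eps)n$ non-isolated vertices, and $q(H)=n^{-\alpha+o(1)}$, then $p_c(H)=(1+o(1))p^*(H)$.
\end{conjecture}

Finally, we did not optimise the constant $5/4$ in Theorem~\ref{th:ratio}, and we do not know whether the bound on the degrees in Theorem~\ref{th:main} can be relaxed to $n^{o(1)}$.

\end{document}
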